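\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\Tj}{\mathrm{Tj}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\pD}[1]{{}^{\mathrm p}D^{\le #1}}

\title[Moduli of hyperelliptic curves and hypersurfaces in the wild case]{Cohomology of moduli of hyperelliptic curves and of smooth hypersurfaces in the wild case}
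\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomology of the moduli space of hyperelliptic curves of genus $g$, with coefficients in a local system, is unchanged by reduction modulo an odd prime. Modulo $2$ this is false. We prove that it remains true modulo $2$ in all degrees less than $g/8$, for every local system on the integral moduli space. The method applies in any dimension: for the space of smooth degree-$d$ hypersurface sections of a smooth projective scheme, we prove the same comparison at every prime, in a range of degrees which is linear in $d$ and depends neither on the prime nor on the local system. No normal crossings compactification is used. Instead we show that the vanishing cycles along the discriminant cancel when summed over all equations. We finish by bounding Betti numbers and expressing averages over hyperelliptic curves in characteristic $2$ in terms of cohomology in characteristic $0$.
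\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a complete discrete valuation ring, with fraction field $K$ of characteristic $0$ and algebraically closed residue field $k$ of characteristic $p>0$. When $p\neq 2$, the reduction type of a hyperelliptic curve over $K$ can be read from the way its branch points cluster, exactly as for a degenerating family of complex curves \cite{DDMM}. Fiore and Yelton \cite{FY} describe how this breaks down when $p=2$. An even cluster contributes only if its depth reaches a certain threshold, and there are components coming from discs which contain no branch point.

This paper asks how much of the complex theory survives at $p=2$ when all hyperelliptic curves are considered together. We show that the wild phenomena cancel in a range of cohomological degrees which grows linearly with the genus, and that the same happens for hypersurfaces of any dimension at every prime.

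\subsection{The main problem}

\subsubsection{The specialization map}
Let $\bar R$ be the integral closure of $R$ in $\bar K$, and let $M$ be a smooth scheme or Deligne--Mumford stack of finite type over $R$. By a \emph{local system} on $M$ we mean a locally constant sheaf $L$ of finite abelian groups of order prime to $p$ on $M_{\bar R}$. The order of its monodromy group may be divisible by $p$. Smoothness gives $H^i(M_{\bar R},L)=H^i(M_{\bar K},L)$, so restriction to the special fiber defines a map
\[
\spe\colon H^i(M_{\bar K},L)\longrightarrow H^i(M_k,L).
\]
The source can be computed by topology, while the target governs point counts over finite fields. The problem is to decide when $\spe$ is an isomorphism. The standard sufficient condition is that $M$ have a smooth compactification over $R$ whose boundary has relative normal crossings.

\subsubsection{Hyperelliptic curves}
Let $\HH_g$ be the moduli stack of smooth hyperelliptic curves of genus $g\geq 2$. If $p\neq 2$, then $\spe$ is an isomorphism in all degrees. This comes from the compactification $\overline{\mathcal M}_{0,2g+2}$ of the space of branch loci, whose strata correspond to cluster pictures.

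If $p=2$, the conclusion itself fails. Bergstr\"om \cite{Ber} found that the number of $6$-pointed hyperelliptic curves of genus $3$ over $\mathbb F_q$ is given by one polynomial for odd $q$ and by another for even $q$. If $\spe$ were an isomorphism in all degrees for the tensor powers of the first cohomology of the universal curve, Chebotarev's theorem would force these polynomials to agree. Some restriction on the degree is therefore necessary.

\subsection{A summary of the main results}

\begin{thm}\label{thm H}
Let $p=2$, let $g\ge 2$, and let $r$ be an integer with $0\le r<g/8$. For every local system $L$ on $\HH_g$, the map
\[
\spe\colon H^i(\HH_{g,\bar K},L)\longrightarrow H^i(\HH_{g,k},L)
\]
is an isomorphism for $i\le r$ and is injective for $i=r+1$.
\end{thm}

Taking $L$ to be a direct image, we see that every finite \'etale cover of $\HH_g$ over $R$, whatever its degree, has the same prime-to-$2$ cohomology in characteristics $0$ and $2$ in degrees below $g/8$. This includes all level structures of odd order, abelian or not.

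The same argument works for hypersurfaces of any dimension.

\begin{thm}\label{thm S}
Let $p$ be arbitrary. Let $Y$ be a smooth projective $R$-scheme with geometrically connected fibers of dimension $e\geq 1$ and a very ample line bundle $\OO(1)$. Let $M_d\subset \PP(H^0(Y,\OO(d)))$ be the open subscheme of smooth divisors. If $r\geq 0$ and
\[
d\ \geq\ 24(e+1)^3(r+1),
\]
then for every local system $L$ on $M_d$, the map $\spe\colon H^i(M_{d,\bar K},L)\to H^i(M_{d,k},L)$ is an isomorphism for $i\le r$ and is injective for $i=r+1$.
\end{thm}

Both theorems extend to lisse $\ell$-adic sheaves by passing to the limit. For example, let $Y=\PP^e_{\mathbb Z}$, and let $L$ be any lisse $\ell$-adic sheaf on $M_d$ over $\mathbb Z[1/\ell]$. Then $H^i(M_{d,\bar{\mathbb Q}},L)$ is unramified outside $\ell$ for $i\le r$. We have not tried to optimize the constants.

To count points over a fixed finite field, one must also control the remaining degrees. Let $U_g\subset\A^{3g+5}_{\mathbb Z}$ be the space of pairs $(h,f)$ of binary forms of degrees $g+1$ and $2g+2$ for which the curve $y^2+hy=f$ is smooth. Over $\mathbb C$, it is homotopy equivalent to the space of squarefree binary forms of degree $2g+2$.

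\begin{thm}\label{thm count}
There is an absolute constant $C$ with the following property. Let $\ell$ be odd, and let $L$ be a lisse $\bar{\mathbb Q}_\ell$-sheaf on $\HH_g$ over $\mathbb Z_2$.
\begin{enumerate}[(a)]
\item We have $\sum_i\dim H^i_c(U_{g,\bar{\mathbb F}_2},L)\le C^g\operatorname{rank}L$.
\item The Galois representation $H^i(U_{g,\bar{\mathbb Q}_2},L^\vee)$ is unramified for $i<g/8$. If $L$ is mixed of weights $\le 0$ in characteristic $2$, then for every power $q$ of $2$ we have
\[
\Big|\,q^{-3g-5}\!\!\sum_{x\in U_g(\mathbb F_q)}\!\!\operatorname{tr}(\mathrm{Fr}_x,L)-\sum_{i<g/8}(-1)^i\operatorname{tr}\big(\mathrm{Fr}_q^{-1},H^i(U_{g,\bar{\mathbb Q}_2},L^\vee)\big)\Big|\le C^gq^{-g/16}\operatorname{rank}L,
\]
where $\mathrm{Fr}$ denotes geometric Frobenius.
\end{enumerate}
\end{thm}

For fixed even $q>C^{16}$, the factor $C^gq^{-g/16}$ decays exponentially with $g$.

\subsection{Comparison to other works}

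The wild reduction of a single curve is studied by Lehr and Matignon \cite{LM}, Fiore and Yelton \cite{FY}, and Gehrunger and Pink \cite{GP}. Those works motivate our question, but we do not need to compute any stable model of a hyperelliptic curve.

Ellenberg, Venkatesh and Westerland \cite{EVW} showed how to derive arithmetic statistics over $\mathbb F_q(t)$ from stable homology. This method has led to the Cohen--Lenstra moments \cite{LL} and to the moments of quadratic $L$-functions \cite{BDPW,MPPR} for large odd $q$. These papers rely on tameness for two inputs, namely the comparison with characteristic $0$ and an exponential bound on Betti numbers. Theorems \ref{thm H} and \ref{thm count} provide both inputs on $\HH_g$ for even $q$ and arbitrary coefficients. We do not work out individual statistics here.

For spaces of smooth hypersurfaces, stable cohomology with constant coefficients was studied by Tommasi \cite{To} and Aumonier \cite{Au} over $\mathbb C$, and by Das and Howe \cite{DH} over arbitrary fields. Like \cite{To,DH}, we use Vassiliev's idea of resolving the discriminant by marking singular points \cite{Va}. In those works the terms of the resolution are computed explicitly. This is not possible for an arbitrary local system, and we show instead that the terms vanish in high degrees.

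Richarz \cite{Ri} proved that Braden's hyperbolic localization \cite{Br} commutes with nearby cycles. This treats one marked point in the presence of a global $\Gm$-action. Our main new step, Theorem \ref{thm key}, allows further conditions to be imposed on the special fiber alone. Its proof uses the work of Hansen and Scholze \cite{HS}, in a way related to that of Orgogozo \cite{Or} and Ito \cite{It}. Wan and Zhang \cite{WZ} have used perversity in mixed characteristic to bound Betti numbers, as we do in \S\ref{sec betti}.

\subsection{Outline of the paper}

The failure of $\spe$ to be an isomorphism is measured by the cohomology of a complex of nearby cycles on the discriminant. In \S\ref{sec nearby} we filter nearby cycles by the contributions of finitely many concentric discs. In \S\ref{sec product} we show that a local system, being defined over $R$, decomposes locally wherever the discriminant does. These two results are combined into a vanishing theorem in \S\ref{sec key}. In \S\ref{sec equations} we check its hypothesis outside a locus of large codimension. Theorems \ref{thm H} and \ref{thm S} are proved in \S\ref{sec proof}, and Theorem \ref{thm count} in \S\ref{sec betti}.

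\subsection{Notations and conventions}

We write $\pi$ for a uniformizer of $R$, and we replace $R$ by finite extensions when convenient. We fix a prime $\ell\ne p$ and put $\Lambda=\mathbb F_\ell$. Unless stated otherwise, sheaves are sheaves of $\Lambda$-modules and complexes are bounded and constructible. For a locally closed subset $\Sigma$, we write $\Lambda_\Sigma$ for the constant sheaf on $\Sigma$ extended by zero. A complex is $\Gm$-\emph{equivariant} if its pullbacks under the action and the projection are isomorphic.

\section{Nearby cycles and discs}\label{sec nearby}

This section collects the general facts that we need, and then describes the nearby cycles along a divisor in terms of a finite chain of discs.

\subsection{Preliminaries}

For a separated $\bar R$-scheme $W$ of finite presentation, let $\Psi$ be the nearby cycles functor from complexes on $W_{\bar K}$ to complexes on $W_k$. It commutes with proper direct images, smooth inverse images, external tensor products and Verdier duality, and it is perverse $t$-exact \cite[\S4]{Il1}.

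A complex $\cA$ on a variety lies in $\pD n$ if $\dim\operatorname{supp}\HH^i(\cA)\le n-i$ for all $i$. This condition is preserved by restriction to a locally closed subset, by tensor product with a sheaf, and by direct image under an affine morphism (Artin's theorem). For such a complex and any subvariety $B$, the hypercohomology spectral sequence gives
\begin{equation}\label{eq support}
H^i_c(B,\cA)=0\qquad\text{for } i>n+\dim B.
\end{equation}

\begin{thm}[{\cite{Br}, \cite[Theorem B]{Ri}}]\label{thm braden}
Let $N$ and $Z$ be affine spaces over a scheme $S$ on which $\ell$ is invertible. Let $\Gm$ act linearly on them, with positive and negative weights respectively. Write $i_N\colon N\to N\times Z$ for the inclusion. For every bounded below equivariant complex $\cA$ on $N\times Z$, we have
\[
R(N\to S)_*\,i_N^!\cA\ \cong\ R(Z\to S)_!\,(\cA|_Z).
\]
When $Z=0$, the isomorphism is restriction to the origin.
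\end{thm}

\subsection{Filtering nearby cycles by discs}

Let $t$ be the coordinate on $\A^1$, and let $\KK$ be a complex on $(\A^1\times W)_{\bar K}$. For nonzero $a\in\bar R$, let $\KK_a$ be its pullback under $t\mapsto at$. Let $\GG_a$ be the restriction of $\Psi\KK_a$ to $\Gm\times W_k$, extended by zero to $\A^1\times W_k$. Write $q\colon \A^1\times W_k\to W_k$ for the projection.

\begin{prop}\label{prop discs}
There are nonzero nonunits $a_1,\dots,a_\nu\in\bar R$ such that $(\Psi\KK)|_{t=0}$ is an iterated extension of $\Psi(\KK|_{t=0})$ and the complexes $Rq_*\GG_{a_1},\dots,Rq_*\GG_{a_\nu}$.
\end{prop}

\begin{proof}
We begin by choosing a model of the $t$-line. Let $\Omega$ be an algebraic closure of $\bar K(t)$, and let $O\supset\bar R$ be a valuation ring of $\Omega$. By \cite[Theorem 1.7]{HS}, the complex $\KK_\Omega$ on $W_\Omega$ extends to a complex on $W_O$ which is universally locally acyclic (ULA) over $O$. By \cite[Proposition 1.8]{HS}, this extension descends to a ULA complex over a finitely generated $\bar R$-subalgebra of $O$. The space of all such $O$ is quasi-compact, so finitely many subalgebras suffice.

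We thus obtain a finite Galois cover $\varphi\colon S'_{\bar K}\to\PP^1_{\bar K}$ with group $\Gamma$, a proper model $S'$, and a finite set $\Xi\subset\PP^1(\bar K)$ containing $0$, $\infty$ and the branch points, with the following property. Zariski locally on $S'$, there is a complex $\KK'$ on $S'\times W$ which is ULA over $S'$ and agrees with $\varphi^*\KK$ on the generic fiber away from $\Xi$.

This property passes to models dominating $S'$. By semistable reduction, we may therefore assume that $S'$ is semistable, is $\Gamma$-equivariant and maps to $\PP^1_{\bar R}$, and that the points of $\varphi^{-1}(\Xi)$ specialize to distinct smooth points. Then $S'/\Gamma$ is semistable and $\Xi$ specializes to distinct smooth points of it. Above each of its nodes lie nodes of $S'$, with one branch above each branch \cite[Proposition 10.3.48]{Liu}.

Let $C_0,\dots,C_\nu$ be the chain of components of $(S'/\Gamma)_k$ leading from the strict transform of $\PP^1_k$ to the component on which $0$ specializes. Contract all other components, and call the resulting model $S$. The line $C_i$ corresponds to a disc $a_i\bar R$ and has coordinate $t/a_i$. For $i\geq 1$, its point $\infty$ is glued to the point $0$ of $C_{i-1}$. The map $S'\to S$ is finite near these nodes and near $0\in C_\nu$, and no point of $\Xi\smallsetminus\{0\}$ specializes to any of them.

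Let $\GG$ be the complex of nearby cycles of $\KK$ on $S_k\times W_k$. We claim the following.
\begin{enumerate}[(i)]
\item For $i\geq1$, the restriction of $\GG$ to $C_i\times W_k$ is the derived direct image of its restriction to $(C_i\smallsetminus\{\infty\})\times W_k$.
\item The restriction of $\GG$ to the fiber over $0\in C_\nu$ is $\Psi(\KK|_{t=0})$.
\end{enumerate}
Both claims are clear for complexes supported over $\Xi$, so we may replace $\KK$ by its extension by zero from the complement of $\Xi$. Then $\KK$ is the complex of derived $\Gamma$-invariants of $\varphi_*\varphi^*\KK$, and it is enough to prove the corresponding claims on $S'$.

Since $\KK'$ is ULA, tensoring with it commutes with direct images along open immersions into $S'$, and it continues to do so after base change. We are thus reduced to two facts about the constant sheaf on a semistable curve. At a node $uv=c$, the restriction of $\Psi\Lambda$ to one branch is the direct image of $\Lambda$ from the punctured branch. Indeed, both stalks are $\Lambda$ in degree $0$ and are spanned by the Kummer class of $u$ in degree $1$. At a smooth point, the constant sheaf extended by zero across a section has zero nearby cycles. This proves the claims.

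By proper base change, $(\Psi\KK)|_{t=0}$ is the direct image of the restriction of $\GG$ to the fiber of $S_k$ over $0\in\PP^1_k$. That fiber is the disjoint union of the point $0\in C_\nu$ and the sets $C_i\smallsetminus\{0\}$ for $1\le i\le\nu$. The point contributes $\Psi(\KK|_{t=0})$ by (ii). On $C_i\smallsetminus\{0,\infty\}$ we have $\GG=\Psi\KK_{a_i}$, so $C_i\smallsetminus\{0\}$ contributes $Rq_*\GG_{a_i}$ by (i).
\end{proof}

\section{Local systems on a product}\label{sec product}

Near a hypersurface with several singular points, the discriminant is typically a union of pieces which depend on separate variables. We show here that a local system on its complement can be separated in the same way.

For $i=1,2$, let $V_i$ be a smooth $R$-scheme, let $o_i\in V_i(k)$, and let $D_i\subset V_i$ be a closed subset which is nowhere dense in the special fiber. Let $V_i^\circ$ be the complement of $D_i$ in the henselization of $V_i$ at $o_i$. Let $V^\circ$ be the complement of $(D_1\times V_2)\cup(V_1\times D_2)$ in the henselization of $V_1\times_R V_2$ at $(o_1,o_2)$.

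\begin{prop}\label{prop product}
Let $T\to V^\circ$ be a torsor under a finite group. After a finite extension of $R$, there are finite \'etale surjections $T_i\to V_i^\circ$ such that $T$ becomes trivial on the cover of $V^\circ$ induced by $T_1\times_R T_2$.
\end{prop}

\begin{proof}
By purity of the branch locus, we may discard the components of $D_i$ of codimension at least $2$. So assume that $D_i$ is given by $\delta_i=0$, with $\pi\nmid\delta_i$. Let $A_1$ and $A_2=R[[x]]$ be the completed local rings at $o_1$ and $o_2$, where $x$ is a tuple of variables. Let $B$ be the normalization of $A_1[[x]]$ in $T$. By excellence, completion preserves the connected components of finite \'etale covers of $V^\circ$. It is therefore enough to find the required section after completion.

\emph{Step 1: Taylor coefficients.} Let $w$ be an $R$-point of $A_2$ with $\delta_2(w)\ne0$. After a translation, it is given by $x=0$. Let $T_w$ be the restriction of $T$ to this slice, and let $B_w$ be the normalization of $A_1[1/\delta_2(w)]$ in $T_w$. Since $T$ is \'etale, each $b\in B$ has a Taylor expansion $\sum b_\alpha x^\alpha$ along the slice, with $b_\alpha\in B_w[1/\delta_1]$. We claim that $b_\alpha\in B_w$.

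The generic points of the divisor $\delta_1=0$ have characteristic $0$. \'Etale locally at each of them, $T$ is therefore obtained by extracting a root of a prime factor of $\delta_1$, and this factor lies in $A_1$. Hence the derivations $\partial/\partial x_j$ preserve the normal ring $B[1/\pi\delta_2]$. It follows that $b_\alpha=(\partial^\alpha b/\alpha!)|_{x=0}$ is integral over $A_1[1/\pi]$. No prime of height one contains both $\pi$ and $\delta_1$, so the claim follows.

\emph{Step 2: the case $\delta_2=1$.} By Step 1, Taylor expansion is an equivariant homomorphism $B\to B_w[[x]]=B_w\otimes_{A_1}A_1[[x]]$. A morphism of torsors is an isomorphism, so $T$ is the pullback of $T_w$.

\emph{Step 3: construction of $T_2$ and $T_1$.} The torsor $T$ is defined over an \'etale neighborhood of $(o_1,o_2)$. In that neighborhood, consider the component through the base point of the inverse image of $V_{1,k}\times\{o_2\}$. Choose a closed point on it at which $\delta_1\neq 0$, and apply Step 2 there with the two factors exchanged. This gives a cover $T_2\to V_2^\circ$ which trivializes $T$ \'etale locally at that point, and hence also \'etale locally at the generic point of the component.

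After extending $R$ and passing to a component of $T_2$, we may assume that the normalization $A_2'$ of $A_2$ in $T_2$ is a domain with an $R$-point $w'$, lying over a point $w$ as in Step 1. Let $E$ be the completed strict henselization of $A_1$ at $(\pi)$. The ring $E[[x]]$ is strictly henselian, and its closed point lies over the generic point just considered. Thus $T$ is trivial over $E[[x]]\otimes_{A_2}A'_2[1/\delta_2]$.

Evaluating at $w'$ shows that $T_w$ is unramified at $(\pi)$. By purity it extends to a torsor $T_1\to V_1^\circ$. Let $A_1'$ be the normalization of $A_1$ in $T_1$. Then $E'=A_1'\otimes_{A_1}E$ is a product of copies of $E$, so there is a section
\[
\xi\colon B\longrightarrow E'[[x]]\otimes_{A_2}A_2'[1/\delta_2].
\]
Translating it by a group element on each factor, we may assume that its value at $w'$ is the tautological section of $T_w$ over $T_1$.

\emph{Step 4: descent of $\xi$ from $E'$ to $A_1'$.} Choose $\omega_1,\omega_2,\ldots\in A_2'$ linearly independent over $A_2$, and a nonzero $\gamma\in \delta_2A_2$ with $\gamma A_2'\subset\bigoplus A_2\omega_j$. Let $b\in B$. After multiplying $b$ by a power of $\gamma$, we can write $\xi(b)=\sum c_j\otimes\omega_j$ with $c_j\in E'[[x]]$.

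Let $\lambda\colon E'\to R$ be an $R$-linear form vanishing on $A_1'$, and apply it to power series coefficientwise. The expansion of $\xi(b)$ at $w'$ is the Taylor expansion of $b$, whose coefficients lie in $A_1'[1/\pi]$ by Step 1. Hence the element $\sum\lambda(c_j)\omega_j$ of the noetherian domain $A_2'[1/\pi]$ vanishes to infinite order at $w'$. It is therefore zero, so $\lambda(c_j)=0$ for all $j$.

Since $A_1'$ is normal, the map $A_1'/\pi\to E'/\pi$ is injective. Both rings are $\pi$-adically complete and torsion-free. By lifting a basis of $A_1'/\pi$ and an extension of it to a basis of $E'/\pi$, we see that $A_1'$ is the common kernel of the forms $\lambda$. Thus $c_j\in A_1'[[x]]$.

We conclude that $\xi$ takes values in $A_1'[[x]]\otimes_{A_2}A_2'[1/\gamma]$. It is then a section of $T$ over a dense open subset of the required cover, and it extends by normality.
\end{proof}

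\begin{cor}\label{cor product}
Let $L$ be a local system of $\Lambda$-modules on $V^\circ$. After a finite extension of $R$, the extension by zero of $L$ has a right resolution by finite direct sums of copies of $\KK_1\boxtimes\KK_2$, where $\KK_i$ is the extension by zero of a local system on $V_i^\circ$.
\end{cor}

\begin{proof}
Choose $T_1$ and $T_2$ whose product trivializes $L$, and let $\KK_i$ be the direct image of the constant sheaf on $T_i$, extended by zero. On $V^\circ$, the sheaf $L$ embeds in a sum of copies of $\KK_1\boxtimes\KK_2$. The cokernel is trivialized by the same cover, so we may repeat.
\end{proof}

\begin{rmk}
It is essential that $T$ be \'etale over the special fiber as well. The cover $y^p=1+px_1x_2$ of the generic fiber is not trivialized by any product of covers.
\end{rmk}

\section{A vanishing theorem}\label{sec key}

We now combine the two preceding sections. Let $\bX=N\times Z$ be an affine space of relative dimension $n$ over $R$. Let $\Gm$ act diagonally on it, with positive weights on the coordinates $t_1,\dots,t_c$ of $N$ and negative weights on $Z$. Put $\bX^i=\{t_1=\dots=t_i=0\}$, so that $\bX^0=\bX$ and $\bX^c=Z$. Suppose that we are given
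\begin{itemize}
\item a $\Gm$-stable closed subset $D\subset\bX$ which contains $Z$ and is nowhere dense in $\bX_k$;
\item an equivariant local system on $\bX\smallsetminus D$, whose extension by zero we denote by $\KK$; and
\item a $\Gm$-stable locally closed subset $\Sigma\subset\bX_k$.
\end{itemize}

\begin{dfn}\label{dfn split}
A point $z\in Z(k)$ is \emph{split} if some \'etale neighborhood of $z$ in $\bX$ has an \'etale map to a product $V_1\times_RV_2$ of smooth $R$-schemes such that
\begin{enumerate}[(a)]
\item $D$ is the inverse image of $(D_1\times V_2)\cup(V_1\times D_2)$ for closed subsets $D_i\subset V_i$;
\item each $\bX^i$ is the inverse image of a closed subscheme of $V_1$; and
\item $\Sigma$ is the inverse image of a locally closed subset of $V_{2,k}$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{thm key}
Let $B\subset Z_k$ be a closed subset outside of which every point of $Z(k)$ is split. Then
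\[
H^i_c(Z_k\cap\Sigma,\Psi\KK)=0\qquad\text{for } i>n+\dim B+1 .
\]
\end{thm}

\begin{proof}
Apply Proposition \ref{prop discs} to $\bX^{j-1}=\A^1\times\bX^j$ for $j=1,\dots,c$ in turn. Since $\KK|_Z=0$, we find that $(\Psi\KK)|_{Z_k}$ is an iterated extension of complexes $(Rq_*\GG)|_{Z_k}$. Here $W=\bX^j_k$ for some $j$, the map $q\colon\A^1\times W\to W$ is the projection, and $\GG=\GG_a$ is formed from $\KK|_{\bX^{j-1}}$ for some nonunit $a$. Each such $\GG$ is equivariant, lies in $\pD n$, and vanishes on $0\times W$. It suffices to prove the asserted vanishing for the source of the natural map
\[
\theta\colon (Rq_*\GG)\otimes\Lambda_{\Sigma\cap W}\longrightarrow Rq_*\GG',\qquad\text{where }\ \GG'=\GG\otimes q^*\Lambda_{\Sigma\cap W}.
\]

We first show that the target contributes nothing. Write $W=N'\times Z_k$. Using Theorem \ref{thm braden} on $W$, then base change, and then Theorem \ref{thm braden} on $\A^1\times W$, we get
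\[
R\Gamma_c(Z_k,Rq_*\GG')\cong R\Gamma(N',i^!Rq_*\GG')\cong R\Gamma(\A^1\times N',i^!\GG')\cong R\Gamma_c(0\times Z_k,\GG')=0 .
\]

We next show that $\theta$ is an isomorphism at every split point $z$. Let $\iota\colon\A^1\times W\to\PP^1\times W$ be the inclusion. By the projection formula for the proper map $\PP^1\times W\to W$, it is enough to see that
\begin{equation}\label{eq kunneth}
(R\iota_*\GG)\otimes\Lambda_{\Sigma\cap W}\longrightarrow R\iota_*\GG'
\end{equation}
is an isomorphism at $(\infty,z)$.

The scheme $\PP^1\times W$ is the inverse image of $W$ in the blow-up of $\bX^{j-1}$ along $(t_j,a)$. Its sections $0$ and $\infty$ are cut out by the strict transforms of $\bX^j$ and of the special fiber. Away from these sections, $\GG$ is the complex of nearby cycles of $\KK$ on this blow-up. By Definition \ref{dfn split}(b), the blow-up and both sections are pulled back from $V_1$ near $z$.

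By Corollary \ref{cor product} and the spectral sequence of a right resolution, we may assume that $\KK=\KK_1\boxtimes\KK_2$. Since $\Psi$ commutes with external products, we then have $\GG=\GG_1\boxtimes\GG_2$. The map $\iota$ is pulled back from the first factor and $\Sigma$ from the second. Hence \eqref{eq kunneth} is an isomorphism, by the K\"unneth formula for direct images over $k$.

The cone of $\theta$ lies in $\pD n$ because $q$ is affine, and its restriction to $Z_k$ is supported on $B$. The theorem now follows from \eqref{eq support} and the long exact sequence.
\end{proof}

\section{Spaces of equations and their degenerations}\label{sec equations}

The aim of this section is to place the equations which are singular at finitely many given points in the setting of \S\ref{sec key}. We treat Theorems \ref{thm H} and \ref{thm S} together, calling them cases (H) and (S).

\subsection{The two settings}\label{sec settings}

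\begin{enumerate}
\item[(H)] Here $p=2$, the surface $Y$ is the total space of $\OO(g+1)$ over $\PP^1_R$, and $X$ is the affine space of equations $F=y^2+hy-f$. We put $e=2$, $m=g+1$ and $M=\HH_g$. For a closed point $Q$, we write $\nn_Q$ for the ideal of the fiber of $Y_k\to\PP^1_k$ through $Q$.
\item[(S)] Here $X$ is the affine space $H^0(Y,\OO(d))$. We put $m=\lfloor d/2\rfloor$ and $M=M_d$. We write $\nn_Q$ for the maximal ideal of a closed point $Q$.
\end{enumerate}
Let $n$ be the relative dimension of $X$. Let $U\subset X$ be the open subscheme of smooth equations, with complement $\Delta$.

The map $U\to M$ is a torsor under a group scheme $\mathbf G$. In case (S) this is $\Gm$. In case (H) it is the group generated by linear changes of the coordinates on $\PP^1$ and the substitutions $y\mapsto\lambda y+(\text{a form of degree }g+1)$; see \cite{LK}. In both cases $\mathbf G$ contains a copy of $\Gm$ which acts on $X$ with positive weights. In case (H), this action is $(h,f)\mapsto(\lambda h,\lambda^2f)$.

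Fix $r$ as in the relevant theorem, and put
\[
\text{(H)}\quad s=\rho=g+1-2r;\qquad\qquad \text{(S)}\quad s=\lfloor (m+1)/2\rfloor,\quad \rho=2(e+1)(r+1).
\]
In both cases the hypothesis on $r$ gives
\begin{equation}\label{eq numbers}
s+2r\le m\qquad\text{and}\qquad \rho\ge(2e+2)r+2 .
\end{equation}

\subsection{Zooming in on a point}

Let $P_1,\dots,P_b\in Y(R)$ have distinct reductions. In case (H), assume also that the reductions lie in distinct fibers and that $P_1=(0,0)$. Let $\varepsilon$ be the coordinate on $\A^1$, and put $\bX=X\times\A^1$.

\begin{lemma}\label{lemma zoom}
There are a flat family $\YY\to\A^1_R$ with sections $P_j(\varepsilon)$, and a family of equations $F^\varepsilon$ on $\YY_\varepsilon$ parametrized by $(F,\varepsilon)\in\bX$, whose zero scheme is proper over $\bX$, with the following properties.
\begin{enumerate}[(a)]
\item The map $\YY\to\A^1$ is smooth along the sections. Elsewhere it is smooth or is \'etale locally $\{uv=\varepsilon\}\times\A^{e-1}$. The first section is disjoint from the others.
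\item Over $\varepsilon\ne0$, the data $(\YY_\varepsilon,P_j(\varepsilon),F^\varepsilon)$ are isomorphic to $(Y,P_j,\mu_\varepsilon F)$ for a cocharacter $\mu$ of $\mathrm{GL}(X)$.
\item There are a $\Gm$-action and a decomposition $\bX=N\times Z$ as in \S\ref{sec key}, with $c=e+1$, such that the action preserves the hypersurface $\mu_\varepsilon F=0$. In suitable coordinates along $P_1(\varepsilon)$, the subscheme $\bX^i$ is the locus where the first $i$ of $F^\varepsilon,\partial_1F^\varepsilon,\dots,\partial_eF^\varepsilon$ vanish at $P_1(\varepsilon)$.
\item Let $\varepsilon\in k$, and attach integers $a_Q\ge0$ to the points $Q\in\YY_\varepsilon(k)$, with $\sum a_Q\le m+1$. Then the first-order variations of $F\in X(k)$ surject onto $\bigoplus\OO_Q/(F^\varepsilon,\nn_Q^{a_Q})$. In case (S) they surject onto $\bigoplus\OO_Q/\nn_Q^{a_Q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (H), let $\Gm$ act on $Y$ by $(x,y)\mapsto(\lambda^3x,\lambda^2y)$, and let $\mu$ be the induced action on $X$. The coefficients $h_i$ and $f_i$ of $x^i$ have weights $2-3i$ and $4-3i$. Take $\YY=Y\times\A^1$, $F^\varepsilon=F$ and $P_j(\varepsilon)=\varepsilon^{-1}\cdot P_j$. For $j\ge2$, this section extends to $\varepsilon=0$ with value in the fiber $x=\infty$.

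Give $\varepsilon$ the weight $-1$. The coordinates of positive weight are $(t_1,t_2,t_3)=(f_0,f_1,h_0)$, which proves (c). The ring of the curve is locally free over $\PP^1$ with basis $1,y$, and forms of degree at least $g+1$ surject onto any divisor of degree at most $g+2$. This proves (d).

In case (S), choose a splitting $X=X_0\oplus\dots\oplus X_m$ such that $X_i\oplus\dots\oplus X_m$ consists of the sections vanishing to order at least $i$ along $P_1$. Let $\YY$ be the blow-up of $Y\times\A^1$ along $P_1\times0$, with exceptional divisor $\mathbb E$, and let $P_j(\varepsilon)$ be the strict transform of $P_j\times\A^1$. For $F=\sum F_i$, put $\mu_\varepsilon F=\sum\varepsilon^{m-i}F_i$. This expression is a section $F^\varepsilon$ of $\OO(d)(-m\mathbb E)$. Properties (a) and (b) are clear.

Give $X_i$ the weight $3-2i$ and $\varepsilon$ the weight $-2$. The action multiplies $\mu_\varepsilon F$ by $\lambda^{3-2m}$, and $N=X_0\oplus X_1$. Now (c) holds in the coordinates $x/\varepsilon$, where $x$ is a system of coordinates at $P_1$.

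The sections of $\OO(2)$ on $Y\times\A^1$ which vanish along $P_1\times0$ embed $\YY$ in a projective space over $\A^1$. A product of $m$ of them with a section of $\OO(d-2m)$ lies in $\bigoplus\varepsilon^{m-i}X_i[\varepsilon]$. So (d) follows from the corresponding fact for forms of degree $m$ on projective space.
\end{proof}

From now on we put
\[
D=\{\varepsilon=0\}\cup\{\varepsilon\neq0,\ \mu_\varepsilon F\in\Delta\},\qquad
\Sigma=\{(F,\varepsilon)\in\bX_k:\varepsilon\ne0,\ \mu_\varepsilon F\text{ is singular at }P_2,\dots,P_b\}.
\]

\subsection{A criterion for being split}

Let $z=(F,\varepsilon)\in\bX(k)$ and $Q\in\YY_\varepsilon(k)$. The \emph{Tjurina ideal} $\Tj_Q\subset\OO_Q$ is generated by $F^\varepsilon$ and its partial derivatives. At a point of the double locus $u=v=0$, the derivatives are taken along $u\partial_u-v\partial_v$ and along the remaining coordinates. The same generators define the \emph{critical scheme} of a family of equations.

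Let $s_Q$ be the least integer $a\ge 0$ with $\nn_Q^a\subset\Tj_Q$, or $\infty$ if there is none. We put $\sigma(z)=\sum_Qs_Q$, and we abbreviate $\sigma(F,1)$ to $\sigma(F)$.

\begin{lemma}\label{lemma split}
If $z\in Z(k)$ and $\sigma(z)+2b\le m+1$, then $z$ is split.
\end{lemma}

\begin{proof}
Let $I$ be the product of the ideals of the sections $P_j(\varepsilon)$. At each of the finitely many critical points $Q$ of $z$, put $\mathfrak a_Q=(F^\varepsilon)+I^2\Tj_Q$. If $b_Q$ sections pass through $Q$, then $\mathfrak a_Q\supset\nn_Q^{s_Q+2b_Q}$. By Lemma \ref{lemma zoom}(d), the natural map
\begin{equation}\label{eq ks}
T_FX_k\longrightarrow\bigoplus_Q\OO_Q/\mathfrak a_Q
\end{equation}
is surjective.

In \'etale local coordinates at $Q$, choose functions $G_Q$ and $G_{Q,\alpha}$ over $R$ which lift $F^\varepsilon$ and a basis of $\OO_Q/\mathfrak a_Q$. Form the unfolding $G_Q+\sum_\alpha c_{Q,\alpha}G_{Q,\alpha}$. At $Q_1=P_1(\varepsilon)$, use the coordinates of Lemma \ref{lemma zoom}(c) and take the lifts to be independent of $\varepsilon$.

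Let $V_1$ be the space of the parameters $c_{Q_1,\alpha}$, and let $V_2$ be the space of all the other parameters together with $\varepsilon$. After passing to \'etale neighborhoods, the part through $Q$ of the critical scheme of each unfolding is finite over its parameter space. Let $D_1\subset V_1$ be the image for $Q_1$. Let $D_2\subset V_2$ be the union of the other images and of $\{\varepsilon=0\}$.

Let $(\hat A,\hat\mm)$ be the completed local ring of $\bX$ at $z$. Call two formal families at $Q$ over $\hat A$ equivalent if they differ by a unit and by a coordinate change, both trivial modulo $\hat\mm$. We allow the coordinate changes $x_i\mapsto x_i+\xi_i$ with $\xi_i\in I^2$, and also $(u,v)\mapsto(wu,w^{-1}v)$ on the double locus. To first order, these operations alter an equation by exactly the elements of $\mathfrak a_Q$.

Successive approximation modulo the powers of $\hat\mm$ now shows that the universal equation at $Q$ is equivalent to $G_Q+\sum \hat c_{Q,\alpha}G_{Q,\alpha}$ for some $\hat c_{Q,\alpha}\in\hat\mm$. Together with $\varepsilon$, these elements define a map $\operatorname{Spec}\hat A\to V_1\times V_2$, whose differential along $X_k$ is \eqref{eq ks}.

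Equivalences preserve the critical schemes, and they fix the sections to first order. Hence conditions (a)--(c) of Definition \ref{dfn split} hold over $\hat A$. They follow from finitely many equalities of ideals, where we use Fitting ideals for the images of the critical schemes. By Artin approximation \cite{Ar}, there is a map with the same properties and the same differential on an \'etale neighborhood of $z$. It is smooth at $z$ because \eqref{eq ks} is surjective. Adding the remaining coordinates to $V_2$ makes it \'etale.
\end{proof}

\subsection{Estimating the exceptional loci}

A singular point of a hypersurface is \emph{ordinary} if the quadratic part of its equation is nonzero and defines a smooth quadric in $\PP^{e-1}$. We need to know that equations with large $\sigma$, or with many non-ordinary points, are rare. We start with a local statement in case (S).

\begin{lemma}\label{lemma general form}
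Let $(\OO,\mm)$ be $k[[x_1,\dots,x_e]]$ or $k[[u,v,x_2,\dots,x_e]]/(uv)$. Let $i\ge1$, and let $J$ be a polynomial of degree less than $i$. For a general form $G$ of degree $i$, every $F\equiv J+G \pmod{\mm^{i+1}}$ satisfies $\mm^{3ei}\subset\Tj(F)$.
\end{lemma}

\begin{proof}
Suppose first that $\OO$ is regular. On the chart $x_a=x_1y_a$ ($a\geq 2$) of the blow-up of $\mm$, put
\[
\tau_F=x_1^{-i}\,(F,\ \partial F/\partial y_2,\ \dots,\ \partial F/\partial y_e).
\]
Then $\tau_G$ depends only on $y$, and $\tau_F-\tau_J-\tau_G$ is divisible by $x_1$. The closure of the graph of the rational map $\tau_J$ meets $x_1=0$ in a set $\Theta\subset\A^{e-1}\times\A^e$ of dimension at most $e-1$. For fixed $y$, the linear map $G\mapsto\tau_G(y)\in\A^e$ is surjective. Counting dimensions, we see that the graph of $-\tau_G$ misses $\Theta$ for general $G$. The same holds on the other charts.

Let $\mathrm v$ be a valuation centered at $\mm$, say with $\mathrm v(x_1)=\mathrm v(\mm)$. The entries of $\tau_F$ cannot all have positive value, since the center of $\mathrm v$ would then give a point of $\Theta$ on the graph of $-\tau_G$. Thus $\mathrm v(\Tj(F))\le i\,\mathrm v(\mm)$, which shows that $\mm^i$ is integral over $\Tj(F)$. In a regular local ring of dimension $e$, every ideal contains the integral closure of its $e$th power, by the Brian\c con--Skoda theorem of Lipman and Sathaye \cite{LS}. Hence $\mm^{ei}\subset\Tj(F)$.

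In the singular case, apply this result to the restrictions of $F$ to $v=0$, to $u=0$ and to $u=v=0$. We obtain
\[
u^2\mm^{ei}\subset\Tj(F),\qquad v^2\mm^{ei}\subset\Tj(F),\qquad \mm^{ei}\subset\Tj(F)+(u,v).
\]
The last inclusion gives $\mm^{2ei}\subset\Tj(F)+(u^2,v^2)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lemma codim}
We have the following.
\begin{enumerate}[(a)]
\item For each $\varepsilon\in k$, the set of $F$ with $\sigma(F,\varepsilon)\ge s$ has codimension at least $\rho$ in $X_k$.
\item The set of $F$ with at least $r+1$ non-ordinary singular points has codimension at least $2r+2$ in $X_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\sigma\ge s$, there are distinct points $Q_j$ and integers $1\le a_j\le s_{Q_j}$ with $\sum a_j=s$. We count the conditions which these data impose.

In case (H) we have $\partial F/\partial y=h$. So the points $Q_j$ have distinct coordinates $x_j$, and $h$ vanishes to order at least $a_j$ at $x_j$. These are $s\le g+1$ independent conditions on $h$. Given $h$, each point imposes the further condition $h'(x_j)^2f(x_j)=f'(x_j)^2$ on $f$. These conditions are independent, and they compensate for the freedom to move the $x_j$. This proves (a). At a non-ordinary point we also have $h'(x_j)=0$, so the same count proves (b).

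In case (S), fix a point $Q$ on a stratum of $\YY_\varepsilon$ of dimension $e'\le e$, namely the smooth locus or the double locus. By Nakayama's lemma, the condition $s_Q\ge a\geq 1$ is a constructible condition on $F^\varepsilon$ modulo $\nn_Q^{a+1}$. Let $\kappa$ be its codimension. Since $Q$ is then critical, we have $\kappa\ge e'+1$.

By Lemma \ref{lemma general form}, the term of degree $i$ is constrained, given the lower terms, for each $i\geq 1$ with $3ei<a$. Hence $\kappa\ge\lfloor(a-1)/3e\rfloor$, and so
\[
a\le 3e(\kappa+1)\le 3e(e+2)(\kappa-e')\le3(e+1)^2(\kappa-e').
\]
The conditions at the various $Q_j$ are independent by Lemma \ref{lemma zoom}(d), because $\sum(a_j+1)\le2s\le m+1$. Letting the points move, we get codimension at least $s/3(e+1)^2$, which is at least $\rho$ by the hypothesis on $d$. This proves (a).

For (b), a non-ordinary singularity at a given point imposes at least $e+2$ conditions on the $2$-jet there. The $2$-jets at $r+1$ points are independent, and each point moves in $e$ dimensions.
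\end{proof}

\section{The comparison theorems}\label{sec proof}

We keep the notation of \S\ref{sec settings}, and we write $j\colon U\to X$ for the inclusion. Let $L$ be a local system of $\Lambda$-modules on $M$, pulled back to $U$, and put $\KK=j_!L$. We first bound the cohomology of $\Psi\KK$ on the discriminant and then dualize.

\subsection{Equations singular at given points}

\begin{prop}\label{prop marked}
Let $P\subset Y(k)$ be a set of $b$ points, where $1\le b\le r$. Let $Z_P\subset X_k$ be the space of equations which are singular at every point of $P$. Then $H^i_c(Z_P,\Psi\KK)=0$ for $i>2n-\rho+1$.
\end{prop}

\begin{proof}
In case (H), the space $Z_P$ is empty unless the points lie in distinct fibers, and $\mathbf G$ moves the first point to $(0,0)$. So we may lift the points to $R$ and apply Lemma \ref{lemma zoom}.

The pullback of $L$ to $\bX\smallsetminus D$ under $(F,\varepsilon)\mapsto\mu_\varepsilon F$ is equivariant by Lemma \ref{lemma zoom}(c). By Lemma \ref{lemma split} and \eqref{eq numbers}, every point of $Z(k)$ with $\sigma<s$ is split. By Lemma \ref{lemma codim}(a), the remaining points lie in a closed set of dimension at most $n+1-\rho$.

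Since $\bX$ has relative dimension $n+1$, Theorem \ref{thm key} gives vanishing on $Z_k\cap\Sigma$ in degrees above $2n+3-\rho$. By smooth base change, the cohomology in question is $R\Gamma_c(Z_P,\Psi\KK)\otimes R\Gamma_c(\Gm,\Lambda)$. As $H^2_c(\Gm,\Lambda)\neq0$, the result follows.
\end{proof}

\begin{lemma}\label{lemma ordinary}
If $F\in X(k)$ satisfies $\sigma(F)<s$ and has an ordinary singular point, then $(\Psi\KK)_F=0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma split} with $b=1$ and $\varepsilon=1$, taking $P_1$ to lift the ordinary point. By Corollary \ref{cor product} and the compatibility of $\Psi$ with external products, it suffices to show that $(\Psi\KK_1)_{o_1}=0$ whenever $\KK_1$ is the extension by zero of a local system on $V_1^\circ$.

The family over $V_1$ is a versal deformation of an ordinary quadratic singularity. By \cite[XV, \S1.3]{SGA7}, there are coordinates on $V_1$ in which $D_1$ is given by $c_0=0$, or else, if $p=2$ and $e$ is odd, by $c_1^2=4c_0$.

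In the first case $D_1$ is smooth over $R$. Then $\KK_1$ is locally acyclic by Abhyankar's lemma \cite[XIII, 2.1.11]{SGA7}, and the stalk vanishes. In the second case, the double cover $(c_1,c_0)=(\alpha+\beta,\alpha\beta)$ turns $D_1$ into the smooth divisor $\alpha=\beta$. Since $\ell$ is odd, $\KK_1$ is a direct summand of the direct image of its pullback, and we are reduced to the first case.
\end{proof}

\subsection{Summing over the discriminant}

\begin{prop}\label{prop disc}
We have $H^i_c(\Delta_k,\Psi\KK)=0$ for $i>2n-r-2$.
\end{prop}

\begin{proof}
Let $X^\circ\subset X_k$ be the complement of the closure of $\{\sigma\ge s\}$. By Lemma \ref{lemma codim}(a) and \eqref{eq support}, a subvariety of $X_k\smallsetminus X^\circ$ contributes only in degrees at most $2n-\rho$. So it is enough to prove the assertion on $\Delta_k\cap X^\circ$. For the same reason, Proposition \ref{prop marked} remains true for $Z_P\cap X^\circ$.

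The critical scheme is finite over $X^\circ$. Truncating its alternating \v Cech complex gives an exact sequence of sheaves on $X^\circ$,
\[
0\to\Lambda_{\Delta_k}\to\cA_1\to\dots\to\cA_r\to\mathcal Q\to0 .
\]
The stalk of $\cA_b$ at $F$ consists of the alternating functions on $b$-tuples of distinct singular points of $F$. The stalk of $\mathcal Q$ is zero unless $F$ has at least $r+1$ singular points. We tensor this sequence with $\Psi\KK$ and estimate each term.

The complex $R\Gamma_c(X^\circ,\Psi\KK\otimes\cA_b)$ is the cohomology of the space of pairs $(F,P)$, where $P$ is a set of $b$ singular points of $F$, with coefficients in $\Psi\KK$ twisted by the sign sheaf. The sets $P$ vary in a space of dimension $eb$, and the fiber over $P$ is $Z_P\cap X^\circ$. So this complex lies in degrees at most $2n-\rho+1+2eb$. After the shift by $b-1$, it contributes in degrees at most
\[
2n-\rho+(2e+1)b\ \le\ 2n-r-2,
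\]
by \eqref{eq numbers}.

By Lemma \ref{lemma ordinary}, the complex $\Psi\KK\otimes\mathcal Q$ is supported on equations with at least $r+1$ non-ordinary singular points. This set has dimension at most $n-2r-2$ by Lemma \ref{lemma codim}(b). By \eqref{eq support}, after the shift by $r$, it contributes in degrees at most $n+(n-2r-2)+r=2n-r-2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm H} and \ref{thm S}]
We must show that the homotopy fiber of $\spe$ lies in degrees at least $r+2$. This property is stable under extensions of local systems, so we may assume that $L$ is a local system of $\Lambda$-modules.

We first prove the assertion on $U$. Put $\mathcal N=\Psi Rj_*L$, and consider the triangle
\[
R\Gamma_{\Delta_k}(X_k,\mathcal N)\longrightarrow R\Gamma(X_k,\mathcal N)\longrightarrow R\Gamma(U_k,L).
\]
Since $\Psi$ commutes with duality, the $i$th cohomology group of the first term is dual to $H^{2n-i}_c(\Delta_k,\Psi j_!L^\vee)$. It vanishes for $i<r+2$ by Proposition \ref{prop disc}.

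Let $\mathcal M$ be the derived direct image of $L$ under $U_{\bar K}\to X_{\bar R}$, so that $\mathcal N=\mathcal M|_{X_k}$. This complex is equivariant for a $\Gm$-action with positive weights. By Theorem \ref{thm braden}, applied over the strictly henselian ring $\bar R$ and over $k$, both $R\Gamma(U_{\bar K},L)=R\Gamma(X_{\bar R},\mathcal M)$ and $R\Gamma(X_k,\mathcal N)$ restrict isomorphically to the stalk at the origin of $X_k$. The second arrow of the triangle is therefore $\spe$, and the assertion holds on $U$.

The \v Cech nerve of $U\to M$ has terms $U\times\mathbf G^a$. The group $\mathbf G$ is either $\Gm$ or a Zariski locally trivial bundle over $\PP^1$ whose fiber is a product of copies of $\Gm$ and $\A^1$. Hence $\spe$ is an isomorphism for the constant sheaf on $\mathbf G$. By the K\"unneth formula, the fiber of $\spe$ on each $U\times\mathbf G^a$ lies in degrees at least $r+2$. By cohomological descent, the same is true on $M$.
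\end{proof}

\section{Betti numbers and point counts in the \texorpdfstring{$p=2$}{p=2} setting}\label{sec betti}

In this section we work in case (H), so that $U=U_g$ and $n=3g+5$. We bound the Betti numbers in characteristic $2$ by Euler characteristics of linear sections in characteristic $0$, which we estimate first.

\begin{lemma}\label{lemma euler}
There is an absolute constant $C_0$ such that $|\chi(U_{\mathbb C}\cap A)|\le C_0^g$ for every affine subspace $A\subset X_{\mathbb C}$.
\end{lemma}

\begin{proof}
The equation $(h,f)$ is smooth if and only if $\phi=h^2+4f$ is nonzero and has reduced divisor. For a nonzero $\phi$, the indicator function of this property is $\sum(-1)^{\deg E_1}$, where $E_1$ runs over the reduced effective divisors with $2E_1\le\operatorname{div}\phi$. Apply the same identity to the condition that $E_1$ be reduced, and repeat. We obtain a signed count of chains of effective divisors
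\[
\operatorname{div}\phi\ge2E_1,\quad E_1\ge2E_2,\quad\dots
\]
of length $O(\log g)$.

Fix the degrees of the $E_i$ and their multiplicities at $\infty$, which can be done in $\exp(O(\log^2g))$ ways. Represent each $E_i$ by a binary form whose first nonzero coefficient is $1$, and introduce the cofactors as further unknowns. The degrees decrease geometrically, so there are $O(g)$ unknowns in total.

The set of points of $A$ with $\phi\ne0$, together with such a chain, is thus the difference of two affine algebraic sets defined by equations of degree at most $3$ in $O(g)$ variables. By Milnor's bound \cite{Mi}, these sets have total Betti number $\exp(O(g))$. Integrating the identity against the Euler characteristic proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm count}]
Take $R=W(\bar{\mathbb F}_2)$. By choosing a lattice and reducing it, we see that it suffices to prove (a) for a local system $L$ of $\Lambda$-modules.

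Let $\cP$ be a perverse sheaf on $\PP^n$ over a field, and let $0\le a\le n$. Take a generic linear subspace $\Pi$ of dimension $a$ and two generic hyperplanes $H,H'\subset\Pi$. By Artin's theorem and its dual, the relative cohomology $R\Gamma(\Pi\smallsetminus H',H\smallsetminus H';\cP)$ is concentrated in degree $a-n$ (see \cite[Lemma 3.3]{Be}). Let $\nu_a(\cP)$ be its dimension.

The function $\nu_a$ is additive on exact sequences of perverse sheaves. It equals $|\chi_a-2\chi_{a-1}+\chi_{a-2}|$, where $\chi_a$ is the Euler characteristic of $\cP$ on a generic $\PP^a$ and $\chi_{-1}=\chi_{-2}=0$. The long exact sequences for $H$ and $H'$ give, by induction on $a$,
\begin{equation}\label{eq betti}
\sum_i\dim H^i(\PP^n,\cP)\le(n+1)\sum_{a=0}^n\nu_a(\cP).
\end{equation}

Let $\cP_k$ and $\cP_{\bar K}$ be the extensions by zero of $L[n]$ to the two fibers of $\PP^n_R\supset X$. Since $U$ is the complement of the discriminant hypersurface, the inclusion $U\to\PP^n_R$ is affine. By Gabber's theorems (\cite[\S4]{Il1}, \cite[\S2]{Il2}), the extension by zero of $L[n+1]$ is perverse on $\PP^n_R$, and the cone of $\cP_k\to\Psi\cP_{\bar K}$ is perverse. Thus $\cP_k$ is a perverse subsheaf of $\Psi\cP_{\bar K}$, and $\nu_a(\cP_k)\le\nu_a(\Psi\cP_{\bar K})$.

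We claim that also $\nu_a(\Psi\cP_{\bar K})\le\nu_a(\cP_{\bar K})$. The number $\nu_a(\cP)$ is the generic rank of a complex on the space of triples $(\Pi,H,H')$ with $H\neq H'$ (just the space of points $\Pi$ if $a=0$). To form this complex, one pulls $\cP$ back to the universal $\Pi$, tensors with the constant sheaf extended by $!$ across $H$ and by $*$ across $H'$, and takes the proper direct image. The universal $\Pi$, with its two divisors, is a locally trivial fibration over $\PP^n$, and the divisors have relative normal crossings over $R$. Hence this construction commutes with $\Psi$.

At the generic point of the special fiber of a smooth scheme, $\Psi$ takes invariants under the inertia group. This is a pro-$p$ group, because the value group of $\bar R$ is divisible. The rank can therefore only drop, which proves the claim.

In characteristic $0$, the Euler characteristic of a local system is its rank times that of the space. By Lemma \ref{lemma euler} we get
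\[
\nu_a(\cP_k)\le\nu_a(\cP_{\bar K})\le4C_0^g\operatorname{rank}L,
\]
and (a) follows from \eqref{eq betti}.

For (b), the trace formula and Poincar\'e duality give
\[
q^{-n}\sum_{x\in U(\mathbb F_q)}\operatorname{tr}(\mathrm{Fr}_x,L)=\sum_i(-1)^i\operatorname{tr}\big(\mathrm{Fr}_q^{-1},H^i(U_k,L^\vee)\big).
\]
For $i<g/8$, the comparison on $U$ proved in \S\ref{sec proof} identifies $H^i(U_k,L^\vee)$ with $H^i(U_{\bar{\mathbb Q}_2},L^\vee)$. The identification respects the Galois actions, so the latter group is unramified. By Deligne's theorem \cite{De}, the eigenvalues in the $i$th term have absolute value at most $q^{-i/2}$. By (a), the terms with $i\ge g/8$ therefore contribute at most $C^gq^{-g/16}\operatorname{rank}L$.
\end{proof}

\end{document}
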